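\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\Gd}{\widehat{G}}
\newcommand{\lev}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\DeclareMathOperator{\Sht}{Sht}
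\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sim}{Sim}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[The exterior square $L$-function and the Tate conjecture]{The exterior square $L$-function and the Tate conjecture for $GL(m)$-shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a global function field of any characteristic and $\pi$ a cuspidal automorphic representation of $GL_m$ over $k$ with central character of finite order. We show that the poles of the exterior square $L$-function $L(s,\pi,\wedge^2)$ are accounted for by algebraic cycles on moduli stacks of shtukas. When the connected monodromy group of $\pi$ is $Sp_m$ or $SL_m$, we prove the Tate conjecture for the $\pi$-component of the generic fibers of these stacks, for every level and any number of legs. The same holds for the special fibers at places with maximal Frobenius torus. The proof expresses an intersection number on shtukas as the residue of a Bump--Friedberg integral.
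\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be the function field of a smooth projective geometrically connected curve $X$ over $\Fq$, with ring of ad\`eles $\A$. Let $\pi$ be a cuspidal automorphic representation of $GL_m(\A)$, $m\geq 2$, whose central character has finite order. L.~Lafforgue \cite{LL} attaches to $\pi$ an irreducible $\ell$-adic Galois representation $\phi(\pi)$. The exterior square $L$-function $L(s,\pi,\wedge^2)$ has a pole at $s=1$ exactly when $\phi(\pi)$ preserves a symplectic form.

Tensor products of exterior powers of $\phi(\pi)$ and of its dual occur in the cohomology of the smooth stacks $\Sht^{\mu}$ of shtukas of rank $m$, level $\lev$, and type $\mu=(\mu_1,\dots,\mu_r)$. A pole therefore produces Galois invariant cohomology classes, and the Tate conjecture \cite{Tate,Jannsen} asks for algebraic cycles that explain them. In this paper we construct these cycles. Let $G_\pi$ be the identity component of the geometric monodromy group of $\phi(\pi)$. With no restriction on the characteristic, the rank, or the level, we prove the following.
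\begin{itemize}
\item (Exterior square cases, Theorem \ref{thm:ext}) Let $\mu=(2,-2)$. For every $\pi$, all Galois invariant classes in the $\pi$-component of the generic fiber are algebraic. They form a space of dimension
\[
\dim \pi^{K_\lev}\cdot \#\{\text{poles of $L(s,\pi,\wedge^2)$ on $\mathrm{Re}(s)=1$, modulo $2\pi i/\log q$}\}.
\]
\item (Generic fiber cases, Theorem \ref{thm:generic}) Suppose that $G_\pi$ is $Sp_m$ or $SL_m$. For every $\mu$, the Tate conjecture holds for the $\pi$-component over the generic point of $X^r$ and over the generic point of each partial diagonal. It holds in all codimensions and over all finite extensions of the base field.
\item (Special fiber cases, Theorem \ref{thm:special}) For the same $\pi$, it holds as well when all legs lie at a place outside $\lev$ whose Frobenius torus is maximal in $G_\pi$.
\end{itemize}
For example, suppose that $m$ is even and $\pi$ has a Steinberg local component. Then the hypothesis on $G_\pi$ holds unless $G_\pi$ is the image of $SL_2$ under $\mathrm{Sym}^{m-1}$ (Corollary \ref{cor:st}).

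Integral representations of $L(s,\pi,\wedge^2)$ were found by Jacquet and Shalika \cite{JS90} and by Bump and Friedberg \cite{BF}. The linear period over $GL_n\times GL_n\subset GL_{2n}$, which appears as a residue, was studied by Friedberg and Jacquet \cite{FJ}. In odd characteristic, Jo \cite{Jo} proved that the local $L$-factors defined by both families of integrals are the Artin factors of $\phi(\pi)$; see \cite{JLS,Rag} for recent work on $\varepsilon$-factors. These results match the analytic theory with the Galois side. Our aim is to match both with geometry.

The model for such a statement is the theorem of Harder, Langlands, and Rapoport \cite{HLR}, in which Hirzebruch--Zagier curves explain the poles of Asai $L$-functions for $GL_2$. It was extended by Ramakrishnan \cite{Ram} and by Getz and Hahn \cite{GH}. Over number fields, $GL_m$ has no Shimura variety for $m>2$, and the cycles that Ash and Ginzburg \cite{AG} attach to linear periods are only topological. Over function fields, Yun and Zhang \cite{YZ} and Wang \cite{Wang} have studied special cycles on the total space of $\Sht^\mu$ in connection with derivatives of $L$-functions. Xiao and Zhu \cite{XZ} use the geometric Satake equivalence to obtain the Tate classes on special fibers of Shimura varieties when the Satake parameter is sufficiently general. A symplectic Satake parameter in $GL_m$, $m\geq4$, is not general, and it carries further Tate classes. The Tate conjecture has also recently been established for abelian varieties over finite fields (see \cite{Milne}). We make no use of this, and our theorems do not require $\phi(\pi)$ to come from an abelian variety.

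Our cycles consist of the shtukas of rank $m=2n$ that split into two shtukas of rank $n$ with the same legs. For $\mu=(2,-2,\dots,2,-2)$ they have exactly half the dimension of the fiber, and the difficulty is to show that their $\pi$-components are not zero. In \cite{HLR} one integrates a differential form over the cycle. Here we let the legs collide instead. On the diagonal, V.~Lafforgue's creation operator \cite{VL} turns a cusp form into a combination of products of Grassmannians. An excess intersection computation shows that the pairing of this class with our cycle is a non-zero multiple of the linear period (Theorem \ref{thm:intersection}). Xue's smoothness theorem \cite{XueSmooth} carries the non-vanishing back to the generic fiber. The first fundamental theorem of invariant theory then generates all the remaining classes.

The case $G_\pi=SL_m$ needs no periods and is a formal consequence of \cite{VL,XueSmooth}, so the substance of the paper is the symplectic case. Our description of the $\pi$-component follows an argument of Drinfeld and of Lafforgue and Zhu \cite{LZ}. The expectation that $GL_n\times GL_n$ should detect the invariants of $Sp_{2n}$ comes from the theory of the dual group of a spherical variety \cite{GN,BZSV}. We do not obtain the whole Tate conjecture for shtukas. The non-cuspidal components are not treated. For other monodromy groups, such as the orthogonal group, we obtain only the classes described in Theorem \ref{thm:invariants}.

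The paper is arranged as follows. Section \ref{sec:coh} recalls the cohomology of shtukas, isolates the $\pi$-component, and lists the operations that preserve algebraic classes. Section \ref{sec:period} deduces the non-vanishing of a linear period from a pole. We compute the intersection number in Section \ref{sec:cycle} and settle the exterior square cases in Section \ref{sec:ext}. Generic and special fibers of arbitrary type are treated in Section \ref{sec:tate}.

\section{Cohomology of Shtukas}
\label{sec:coh}

\subsection{Shtukas and fusion}
We fix a prime $\ell\nmid q$ and an isomorphism $\Ql\simeq\mathbb{C}$. Let $\lev$ be an effective divisor on $X$, let $X_0$ be its complement, and let $K_\lev\subset GL_m(\A)$ be the principal congruence subgroup. We assume that $\pi^{K_\lev}\neq0$. We fix an id\`ele $a$ of non-zero degree on which the central character of $\pi$ is trivial. Let $\bar x$ be a geometric generic point of $X_0$, and let $\Gamma\subset\pi_1(X_0,\bar x)$ be the Weil group. We put $\Gd=GL_m$ over $\Ql$ and denote its standard representation by $V$. For $0\leq e\leq m$ we set $V_e=\wedge^eV$ and $V_{-e}=V_e^\vee$.

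A \emph{type} is a sequence $\mu=(\mu_1,\dots,\mu_r)$ of non-zero integers with $|\mu_i|\leq m$ and $\sum\mu_i=0$. We write $V_\mu=V_{\mu_1}\boxtimes\dots\boxtimes V_{\mu_r}$. A \emph{shtuka} of rank $m$ and type $\mu$ over an $\Fq$-scheme $S$ consists of \emph{legs} $x_1,\dots,x_r\in X_0(S)$ and a chain of vector bundles of rank $m$ on $X\times S$,
\[
\cE_0\dashrightarrow\cE_1\dashrightarrow\dots\dashrightarrow\cE_r\simeq{}^\tau\cE_0:=(\mathrm{id}_X\times\Frob_S)^*\cE_0,
\]
compatibly trivialized along $\lev$. If $\mu_i>0$, then $\cE_{i-1}\subset\cE_i$ and the quotient is a vector bundle of rank $\mu_i$ on the graph of $x_i$. If $\mu_i<0$, the inclusion is reversed and the rank is $-\mu_i$.

Let $\Sht^\mu$ be the stack of these shtukas modulo the action of $a^{\mathbb{Z}}$ by tensor product. It is a Deligne--Mumford stack, smooth over $X_0^r$ of even relative dimension
\[
d=\sum_i|\mu_i|(m-|\mu_i|).
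\]
It is the union of the open substacks of finite type obtained by bounding the Harder--Narasimhan polygon of $\cE_0$ \cite{Var}. Where $x_i\neq x_{i+1}$, the $i$-th and $(i+1)$-st modifications can be interchanged canonically.

\begin{definition}
A \emph{fusion system} $M$ assigns to each finite set $I$ a $\Ql$-linear functor $W\mapsto M_{I,W}$ from finite-dimensional algebraic representations of $\Gd^I$ to representations of $\Gamma^I$. To each map $\zeta:I\to J$ it assigns $\Gamma^J$-equivariant isomorphisms $M_{I,W}\simeq M_{J,W^\zeta}$, functorial in $W$ and compatible with composition. Here $W^\zeta$ is the restriction of $W$ along $\Gd^J\to\Gd^I$.
\end{definition}

We write $M_\emptyset=M_{\emptyset,\mathbf 1}$. For $\gamma\in\Gamma$, the \emph{excursion operator} $S(\gamma)$ is the composite
\[
M_{I,W}\longrightarrow M_{I\sqcup\{1,2\},W\boxtimes V\boxtimes V^\vee}\xrightarrow{\ \gamma\ }M_{I\sqcup\{1,2\},W\boxtimes V\boxtimes V^\vee}\longrightarrow M_{I,W}.
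\]
The outer maps come from fusion and from $\mathbf 1\to V\otimes V^\vee\to\mathbf 1$, and $\gamma$ acts on the leg carrying $V$. We collect the results we need from \cite[\S4, Propositions 6.2 and 7.1]{VL}, \cite{XueFinite}, and \cite{XueSmooth}.

\begin{theorem}[V.~Lafforgue, C.~Xue]
\label{thm:LX}
For $j\in\mathbb{Z}$ there are ind-smooth sheaves $\cH^j_{I,W}$ on $X_0^I$, equipped with partial Frobenius isomorphisms $F_i$, $i\in I$, and having the following properties. Let $\sH^j_{I,W}$ denote the stalk at $(\bar x,\dots,\bar x)$.
\begin{enumerate}[label=$(\mathrm{\roman*})$]
\item The sheaf $\cH^j_{\{1,\dots,r\},V_\mu}$ is the compactly supported cohomology sheaf of $\Sht^\mu$ whose stalk at a geometric point $y$ is $\mathrm{H}_c^{d+j}(\Sht^\mu_y,\Ql(d/2))$. Moreover $\sH^0_\emptyset=C_c(GL_m(k)\backslash GL_m(\A)/K_\lev a^{\mathbb{Z}})$, and $\sH^j_\emptyset=0$ for $j\neq0$.
\item Monodromy and the $F_i$ define a continuous action of $\Gamma^I$ on $\sH^j_{I,W}$, and $\sH^j$ is a fusion system. When the $i$-th leg lies over a closed point $v$, the operator $F_i^{\deg v}$ corresponds to a Frobenius element $\Frob_v$ in the $i$-th copy of $\Gamma$.
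\item Hecke operators and pull-back to a higher level are morphisms of fusion systems. They are induced by finite \'etale correspondences wherever the legs avoid the places involved. Each $\sH^j_{I,W}$ is finitely generated over the spherical Hecke algebra at any one place of $X_0$.
\item For $v\in X_0$, the operator $S(\Frob_v)$ is the spherical Hecke operator $T_v$ attached to $V$. On a leg carrying $V$, the element $\Frob_v$ is annihilated by the Hecke polynomial at $v$.
\end{enumerate}
\end{theorem}

Geometrically, $F_1$ is induced by the universal homeomorphism that sends a shtuka to $\cE_1\dashrightarrow\dots\dashrightarrow{}^\tau\cE_0\dashrightarrow{}^\tau\cE_1$. The other $F_i$ are obtained by reordering the legs.

\subsection{Cuspidal components}
By \cite{LL} there is an irreducible representation $\sigma:\pi_1(X_0,\bar x)\to\Gd$, pure of weight zero, such that $\Tr\sigma(\Frob_v)$ is the eigenvalue of $T_v$ on $\pi$. Depending on conventions, $\sigma$ is $\phi(\pi)$ or its dual, possibly twisted by $(-1)^{\deg}$. None of our arguments is sensitive to this choice. We write $W(\sigma)$ for $W$ with $\Gamma^I$ acting through $\sigma$. The next lemma is a variant of the argument of \cite{LZ}.

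\begin{lemma}
\label{lem:fusion}
Let $M$ be a fusion system on which $S(\gamma)=\Tr\sigma(\gamma)$ for all $\gamma\in\Gamma$. If the diagonally embedded center of $\Gd$ acts trivially on $W$, then
\[
M_{I,W}\simeq M_\emptyset\otimes W(\sigma).
\]
This isomorphism is functorial in $W$ and $M$, and compatible with fusion.
\end{lemma}

\begin{proof}
Since $\Gd$ is reductive, there is an algebraic representation $A$ of $\Gd$, possibly of infinite dimension, with $M_{\{0\},W}=(A\otimes W)^{\Gd}$ functorially in $W$. Fusion gives $M_{I,W}=(A\otimes W)^{\Gd}$ for every $I$.

The action of $\gamma$ on the second leg of $M_{\{0,1\},W\boxtimes W'}$ is functorial in $W$. It therefore comes from a $\Gd$-endomorphism $\varrho_{W'}(\gamma)$ of $A\otimes W'$. The actions on different legs commute, so the matrix entries of all the $\varrho_{W'}(\gamma)$ generate a commutative subalgebra $R$ of $\End(A)$. By fusion, $\varrho_{W'}(\gamma)$ is compatible with tensor products in $W'$. Tannaka duality gives a homomorphism $\varrho:\Gamma\to\Gd(R)$ through which every leg acts. The action of $g\in\Gd$ on $R$ carries $\varrho$ to $g^{-1}\varrho g$. Our hypothesis says that $\Tr\varrho=\Tr\sigma$.

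Choose $\gamma_1,\dots,\gamma_{m^2}$ such that the $\sigma(\gamma_i)$ form a basis of the matrix algebra $\mathcal{M}_m(\Ql)$. The Gram matrix $(\Tr\varrho(\gamma_i\gamma_j))$ is invertible, so the $\varrho(\gamma_i)$ form an $R$-basis of $\mathcal{M}_m(R)$. If $b\in\Ql[\Gamma]$ satisfies $\sigma(b)=0$, then $\Tr\varrho(b\gamma_i)=0$ for all $i$, and hence $\varrho(b)=0$. Thus $\sigma(\gamma)\mapsto\varrho(\gamma)$ defines an automorphism of $\mathcal{M}_m(R)$. This is a point $u\in PGL_m(R)$ with $\varrho=u\sigma u^{-1}$, and $g\in\Gd$ carries $u$ to $g^{-1}u$.

Through $u$, the subspace $A_0$ of $A$ fixed by the center becomes a quasi-coherent sheaf on $PGL_m$ that is equivariant for left translation. Hence $A_0=\mathcal{O}(PGL_m)\otimes A^{\Gd}$. It follows that $u$ maps $A^{\Gd}\otimes W$ isomorphically onto $(A\otimes W)^{\Gd}$, and this map intertwines $\sigma$ with $\varrho$. The compatibilities are clear from the construction.
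\end{proof}

Let $\Sigma$ be a finite set of places containing the support of $\lev$. Let $\mathbb{T}$ be the spherical Hecke algebra away from $\Sigma$, and $\m\subset\mathbb{T}$ the maximal ideal attached to $\pi$.

\begin{proposition}
\label{prop:component}
For each type $\mu$ there is an element $e_\pi\in1+\m$ that acts on $\bigoplus_j\sH^j_{\{1,\dots,r\},V_\mu}$ as a projector onto the $\m$-eigenspace. This eigenspace lies in degree $j=0$ and is isomorphic to
\[
\pi^{K_\lev}\otimes V_\mu(\sigma),
\]
compatibly with fusion, morphisms of representations, Hecke operators, and change of level.
\end{proposition}

\begin{proof}
Let $M$ be one of the fusion systems $\sH^j/\m\sH^j$ and $\m\sH^j/\m^2\sH^j$. Its terms are finite-dimensional by Theorem \ref{thm:LX}(iii). By (iv), for $v\notin\Sigma$ the eigenvalues of $\Frob_v$ on a leg carrying $V$ are eigenvalues of $\sigma(\Frob_v)$, so they are $\ell$-adic units. The action of $\Gamma$ on that leg therefore extends continuously to $\pi_1(X_0,\bar x)$. Now (iv) and the Chebotarev density theorem give $S(\gamma)=\Tr\sigma(\gamma)$ on $M$. Thus Lemma \ref{lem:fusion} applies.

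A linear form on $\sH^0_\emptyset/\m^2\sH^0_\emptyset$ is an automorphic form with the generalized Hecke eigenvalues of $\widetilde\pi$. It is cuspidal by the classification theorem of \cite{JS81}, and it lies in $\widetilde\pi^{K_\lev}$ by strong multiplicity one. Hence $\sH^0_\emptyset/\m\sH^0_\emptyset=\pi^{K_\lev}$ and $\m\sH^0_\emptyset=\m^2\sH^0_\emptyset$.

For $W=V_\mu$ we conclude that
\[
\sH^0/\m\sH^0\simeq\pi^{K_\lev}\otimes V_\mu(\sigma),\qquad \m\sH^0=\m^2\sH^0,\qquad \sH^j=\m\sH^j\quad(j\neq0).
\]
By Nakayama's lemma, some $e_\pi\in1+\m$ annihilates the finitely generated module $\m\sH^0\oplus\bigoplus_{j\neq0}\sH^j$. Such an element is the required projector.
\end{proof}

For dimension reasons the eigenspace does not depend on $\Sigma$. It defines a local system $\cH^\mu_\pi$ on $X_0^r$. We denote the dual local system by $\cK^\mu$. Its stalk at the base point is
\begin{equation}
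\label{eq:stalk}
(\pi^{K_\lev})^\vee\otimes V_\mu(\sigma)^\vee.
\end{equation}

\subsection{Algebraic classes}
Let $y$ be a geometric point of $X_0^r$. We take $\Sigma$ to contain every place at which a leg of $y$ lies. By Poincar\'e duality, the cohomology of $\Sht^\mu_y$ is the dual of its compactly supported cohomology. Its \emph{$\pi$-component} consists of the linear forms that factor through $e_\pi$. By Proposition \ref{prop:component}, this component lies in the middle degree and is identified with
\[
\cK^\mu_y\subset\mathrm{H}^d(\Sht^\mu_y,\Ql(d/2)).
\]

An element of $\cK^\mu_y$ is a \emph{Tate class} if it is fixed by an open subgroup of the Galois group of the point of $X_0^r$ below $y$. It is \emph{algebraic} if it is a $\Ql$-linear combination of classes of closed substacks of codimension $d/2$. The \emph{Tate conjecture for the $\pi$-component} at $y$ asserts that every Tate class in $\cK^\mu_y$ is algebraic.

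The projector $e_\pi$ is a combination of finite \'etale correspondences. Hence $\lambda\in\cK^\mu_y$ is algebraic as soon as it agrees on $(\cH^\mu_\pi)_y$ with integration over some cycle. This finite-dimensional space comes from an open substack of finite type, and it is enough to give the cycle there. The usual intersection theory with rational coefficients \cite{Fulton,Vistoli} is therefore available.

We call a string of consecutive entries of $\mu$ an \emph{elementary block} if it has the form $(e,-e)$, or if it consists of at most $m$ entries that are all equal to $1$ or all equal to $-1$. Let $\mu'$ be obtained by replacing the block by its sum, which we omit if it is zero. When the legs of the block are fused, $V_{\mu'}$ occurs exactly once in $V_\mu$. So $\cK^{\mu'}$ is a direct summand of $\cK^\mu$ over the locus where these legs coincide.

\begin{lemma}
\label{lem:alg}
Algebraic classes have the following properties.
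\begin{enumerate}[label=$(\mathrm{\roman*})$]
\item Let $Y\subset X_0^r$ be closed and irreducible, and let $\cL\subset\cK^\mu|_Y$ be a local subsystem. If the geometric generic stalk of $\cL$ consists of algebraic classes, then so does every stalk.
\item Where the legs of an elementary block coincide, the inclusion $\cK^{\mu'}\to\cK^\mu$ and the projection $\cK^\mu\to\cK^{\mu'}$ preserve algebraic classes.
\item Suppose that $x_i\neq x_j$ for $j<i$ and that $\Frob(x_i)\neq x_j$ for $j>i$. Then $F_i$ identifies the algebraic classes at $(x_1,\dots,x_r)$ with those at $(x_1,\dots,\Frob(x_i),\dots,x_r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Join the generic point of $Y$ to the given point by a strictly henselian trait whose generic point is a field of definition for the cycle. The closure of the cycle is flat over the trait. Integration over a flat family is a morphism of sheaves and commutes with base change \cite[XVIII, 2.9]{SGA4}. So the class of the cycle specializes to the class of the special fiber of its closure.

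(ii) Let $\iota:Y\hookrightarrow\Sht^\mu_y$ be the closed substack on which the composite of the modifications in the block has the type given by their sum. For a block $(e,-e)$, this means that the composite is an isomorphism. Forgetting the intermediate bundles defines $p:Y\to\Sht^{\mu'}_y$. For a block $(e,-e)$, it is a Grassmann bundle of relative dimension $|e|(m-|e|)$. For a block of $e$ equal entries, it is a flag bundle of relative dimension $e(e-1)/2$. In both cases the relative dimension equals the codimension of $Y$.

The maps $p_*\iota^*$ and $\iota_*p^*$ preserve cycle classes. The correspondence $Y$ is pulled back from the convolution Grassmannian, so these maps come from morphisms of Satake sheaves. The first morphism is non-zero, because on stalks it is the trace map of the fiber of $p$. The second is its Verdier dual. By the geometric Satake equivalence and multiplicity one, they are non-zero multiples of the projection onto $V_{\mu'}$ and of its inclusion.

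(iii) The hypotheses allow us to move the $i$-th modification to the front, apply the geometric partial Frobenius, and move it back. The result is a universal homeomorphism between the two fibers.
\end{proof}

In the situation of (i), we say that $\cL$ is \emph{algebraic}.

\section{Bump--Friedberg Integrals and Linear Cycles}

\subsection{Poles and linear periods}
\label{sec:period}
Let $\Sim(\pi)$ be the finite set of id\`ele class characters $\eta$ with $\Hom(\wedge^2\phi(\pi),\eta)\neq0$. We define the set $\Sim(\sigma)$ of characters of $\Gamma$ in the same way. The two sets have the same cardinality. By Schur's lemma, each non-zero $\Hom$ space is a line spanned by a non-degenerate alternating form. So if $\eta\in\Sim(\pi)$, then $m=2n$ is even and $\eta^n$ is the central character of $\pi$. In particular $\eta$ has finite order.

The representation $\wedge^2\phi(\pi)$ is semisimple and pure of weight zero. By the Grothendieck trace formula and \cite{Deligne}, a unitary character $\eta$ lies in $\Sim(\pi)$ if and only if $L(s,\pi,\wedge^2\otimes\eta^{-1})$ has a pole at $s=1$. The local factors have neither zeros nor poles on $\mathrm{Re}(s)=1$, so a partial $L$-function may be used here.

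Let $m=2n$. Let $H\simeq GL_n\times GL_n$ be the centralizer in $GL_m$ of $\epsilon=\mathrm{diag}(1,0,\dots,1,0)$. We write $h=(h_1,h_2)$, where $h_1$ acts on the odd coordinates and $h_2$ on the even ones. Let $P_j\subset GL_j$ be the mirabolic subgroup and $N_j$ the upper triangular unipotent subgroup, both placed in the upper left corner of $GL_m$. For $R=GL_m$ or $R=P_m$, and for a compact set $\Omega\subset GL_m(\A)$,
\begin{equation}
\label{eq:proper}
R(k)\Omega\cap H(\A)\ \text{ is relatively compact modulo }(H\cap R)(k).
\end{equation}
Indeed, if $\gamma c\in H(\A)$ with $\gamma\in R(k)$ and $c\in\Omega$, then $\gamma^{-1}\epsilon\gamma=c\epsilon c^{-1}$ takes only finitely many values.

For $\eta\in\Sim(\pi)$, $w\in\mathbb{C}$, and $\varphi\in\pi$, we put
\begin{equation}
\label{eq:chi}
\chi(h)=\left|\frac{\det h_1}{\det h_2}\right|^w\eta(\det h_2)^{-1},\qquad
\mathcal{P}_\chi(\varphi)=\int_{H(k)a^{\mathbb{Z}}\backslash H(\A)}\varphi(h)\chi(h)\,dh.
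\end{equation}
We give $K_\lev\cap H(\A)$ volume one. Cusp forms have compact support modulo $GL_m(k)a^{\mathbb{Z}}$, so by \eqref{eq:proper} this integral is a finite sum. The next statement goes back to \cite{BF,FJ}. We include a proof because we need it in every positive characteristic.

\begin{proposition}[Bump--Friedberg, Friedberg--Jacquet]
\label{prop:period}
For each $\eta\in\Sim(\pi)$ there is a $w$ such that $\chi$ has finite order and $\mathcal{P}_\chi$ is not zero on $\pi$.
\end{proposition}

\begin{proof}
Let $\psi$ be a standard non-degenerate character of $N_m(k)\backslash N_m(\A)$, and let $W$ be the Whittaker function of $\varphi$. Note that $\psi$ is trivial on $H\cap N_m$. Let $U_j$ be the unipotent radical of $P_j$, and put $Y_j=U_{j+1}\cdots U_m$. Given a Schwartz--Bruhat function $\Phi$ on $\A^n$ and an integer $\delta$, let $\Psi_\delta$ be the function
\[
\chi(h)\,|\det h_2|^s\,\Phi(e_nh_2)
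\]
on the set where $\deg\det h=\delta$, extended by zero. Here $e_j$ denotes a standard row vector. For $1\leq j\leq m$ we set
\[
\varphi_j(g)=\sum_{\gamma\in N_j(k)\backslash P_j(k)}W(\gamma g),\qquad
I_j=\int_{(H\cap P_j)(k)(H\cap Y_j)(\A)\backslash H(\A)}\varphi_j(h)\Psi_\delta(h)\,dh.
\]
Thus $\varphi_1=W$ and $\varphi_m=\varphi$. We claim that $I_{j+1}=I_j$. We have
\[
\varphi_{j+1}(g)=\sum_{\gamma\in P_j(k)\backslash GL_j(k)}\varphi_j(\gamma g).
\]
Integration over $(H\cap U_{j+1})(k)\backslash(H\cap U_{j+1})(\A)$ retains exactly the terms for which $e_j\gamma$ is supported on the coordinates congruent to $j$ modulo $2$. These rows form one orbit under $(H\cap GL_j)(k)$, with stabilizer $(H\cap P_j)(k)$. This proves the claim, provided that the integrals converge absolutely.

To check convergence, define $I_j^+$ in the same way with $|W|$ and $|\Psi_\delta|$. Discarding terms gives $I_j^+\leq I_{j+1}^+$, so it suffices to bound $I_m^+$. Let $\mathrm{diag}(t_1,\dots,t_m)$ be the torus part of the Iwasawa decomposition of $g$. If $W(g)\neq0$ and $e_mg$ lies in a fixed compact set, then the divisors of $t_i/t_{i+1}$ and of $t_m$ are bounded below. Fixing $\deg\det g$ leaves finitely many possibilities for them. Such $g$ therefore lie in $N_m(k)\Omega$ with $\Omega$ compact, and \eqref{eq:proper} shows that $I_m^+$ is finite.

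We now take factorizable data. Let $S$ be a finite set of places outside which everything is unramified. At $v\notin S$, with Satake parameter $A_v$, Shintani's formula \cite{Shintani} gives the local factor of $\sum_\delta I_1$ as
\[
\sum_{\lambda_1\geq\dots\geq\lambda_m\geq0}s_\lambda(A_v)\,\bigl(q_v^{-w-1/2}\bigr)^{\lambda_1-\lambda_2+\lambda_3-\cdots}\bigl(\eta_v(\varpi_v)^{-1}q_v^{-s}\bigr)^{\lambda_2+\lambda_4+\cdots}.
\]
By Littlewood's identity \cite[I.5]{Macdonald}, this is $L(w+\frac12,\pi_v)L(s,\pi_v,\wedge^2\otimes\eta_v^{-1})$.

At $v\in S$, we use \cite{GK} to choose $W_v$ whose restriction to $P_m$ is supported on $N_m(P_m\cap K')$ and equals $1$ on $P_m\cap K'$. Here $K'$ is a small congruence subgroup. We let $\Phi_v$ be the characteristic function of a sufficiently small neighborhood of $e_n$. Since $H\cap N_mK'=(H\cap N_m)(H\cap K')$, the local factor is a positive constant.

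Summing the identity $I_m=I_1$ over $\delta$, we obtain, for large $\mathrm{Re}(s)$ and $\mathrm{Re}(w)$,
\begin{equation}
\label{eq:BF}
\int_{H(k)a^{\mathbb{Z}}\backslash H(\A)}\varphi(h)\chi(h)E(s,h_2)\,dh=c\,L^S(w+\tfrac12,\pi)\,L^S(s,\pi,\wedge^2\otimes\eta^{-1}),
\end{equation}
where $c>0$ and
\[
E(s,g)=\sum_{j\in\mathbb{Z}}|\det(a^jg)|^s\sum_{\xi\in k^n-\{0\}}\Phi(\xi a^jg).
\]
The inner sum vanishes when $|a^j|$ is large. When $|a^j|$ is small, it equals $|\det(a^jg)|^{-1}\hat\Phi(0)-\Phi(0)$ by Poisson summation. Hence $E(s,g)$ is rational in $q^{-s}$, with at most a simple pole at $s=1$, and the residue is independent of $g$.

The left side of \eqref{eq:BF} is a finite sum, so \eqref{eq:BF} is an identity of rational functions. The function $L^S(w+\frac12,\pi)$ is a non-zero polynomial in $q^{-w}$. We choose $w$ such that $q^{-w}$ is a root of unity and is not one of its zeros. The right side of \eqref{eq:BF} then has a pole at $s=1$, which forces $\mathcal{P}_\chi(\varphi)\neq0$.
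\end{proof}

\subsection{The intersection formula}
\label{sec:cycle}
Let $m=2n$ and $r=2t$, and put
\[
\nu=(1,-1,\dots,1,-1),\qquad \mu=2\nu.
\]
Let $\chi$ be a character of finite order as in \eqref{eq:chi}. In this subsection we assume that $\lev\neq0$ and that $\chi$ is trivial on $K_\lev\cap H(\A)$.

Let $Z$ be the stack of pairs $(\cE'_\bullet,\cE''_\bullet)$ of shtukas of rank $n$ and type $\nu$ with the same legs, modulo the diagonal action of $a^{\mathbb{Z}}$. It is smooth over $X_0^r$ of relative dimension $2r(n-1)=d/2$. Direct sum defines a morphism
\[
f:Z\longrightarrow\Sht^\mu,
\]
where $\cE'_\bullet$ is trivialized by the odd coordinates and $\cE''_\bullet$ by the even ones. The following lemma is a simple case of a general phenomenon (cf.\ \cite{Yun}).

\begin{lemma}
The morphism $f$ is finite.
\end{lemma}

\begin{proof}
Consider a shtuka over an affine scheme $S$. The endomorphisms of the chain $\cE_0\dashrightarrow\dots\dashrightarrow\cE_r$ form a linear $S$-scheme. Its map to the linear scheme $\End(\cE_0)$ is linear and injective on all fibers, so it is a closed immersion. In linear coordinates $b_i$ on $\End(\cE_0)$, compatibility with $\cE_r\simeq{}^\tau\cE_0$ takes the form $b_i^q=\sum_jc_{ij}b_j$. So the endomorphisms of the shtuka form a finite $S$-scheme. The fiber of $f$ is the closed subscheme of idempotents that equal $\epsilon$ along $\lev$ and have rank one on the cokernel of each modification.
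\end{proof}

Taking determinants maps $Z$ to the analogous stack $T$ of pairs of shtukas of rank one. The stack of rank one shtukas of type $\nu$ is the pull-back of the Lang map of the generalized Picard scheme $\Pic_\lev$ along $(x_i)\mapsto\mathcal{O}(\sum\nu_ix_i)$. Thus $T\to X_0^r$ is a torsor under $\Pic_\lev(\Fq)^2/a^{\mathbb{Z}}$. We view $\chi$ as a character of this group, and let $\cL_\chi$ be the associated local system of rank one.

A choice of base point in $T_y$ trivializes $(\cL_\chi)_y$ and turns $\chi$ into a locally constant function on $Z_y$. Pull-back along $f$ and the trace map of $Z\to X_0^r$ define a morphism of sheaves
\[
z_\chi:\cH^\mu_\pi\longrightarrow\cL_\chi,\qquad z_{\chi,y}(\xi)=\int_{Z_y}\chi\cdot f^*\xi.
\]
By construction, every stalk $z_{\chi,y}$ is an algebraic class.

We now take $y=(\bar x,\dots,\bar x)$, with the trivial pair as the base point of $T_y$. Let $\iota:C\hookrightarrow\Sht^\mu_y$ be the closed substack on which $\cE_0=\cE_2=\dots=\cE_r$. On $C$, the bundle $\cE=\cE_0$ and its level structure descend to $\Fq$. This gives a morphism
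\[
p:C\longrightarrow[GL_m(k)\backslash GL_m(\A)/K_\lev a^{\mathbb{Z}}]
\]
whose fibers are products of $t$ Grassmannians of planes. For $\varphi\in\pi^{K_\lev}$ we put $c(\varphi)=\iota_*p^*\varphi$. By the proof of Lemma \ref{lem:alg}(ii), up to a non-zero constant we have
\begin{equation}
\label{eq:creation}
c(\varphi)=\varphi\otimes\mathrm{id}^{\otimes t}\in\pi^{K_\lev}\otimes(V_2\otimes V_2^\vee)^{\otimes t}.
\end{equation}

\begin{theorem}
\label{thm:intersection}
For every $\varphi\in\pi^{K_\lev}$ we have
\[
z_{\chi,y}(c(\varphi))=n^t\,\mathcal{P}_\chi(\varphi).
\]
\end{theorem}

\begin{proof}
By the moduli descriptions, $C_H=f^{-1}(C)$ is scheme-theoretically the locus in $Z_y$ on which both summands satisfy the condition defining $C$. It is a bundle over $[H(k)\backslash H(\A)/(K_\lev\cap H(\A))a^{\mathbb{Z}}]$ with fiber $(\mathbb{P}^{n-1}\times\mathbb{P}^{n-1})^t$. All four stacks $C$, $C_H$, $Z_y$, and $\Sht^\mu_y$ are smooth. The excess intersection formula \cite[Theorem 6.3]{Fulton} gives
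\[
z_{\chi,y}(c(\varphi))=e\cdot\mathcal{P}_\chi(\varphi),
\]
where $e$ is the degree, on one fiber of $C_H$, of the top Chern class of the excess bundle
\[
\mathcal{N}=f^*N_{C/\Sht^\mu_y}\big/N_{C_H/Z_y}.
\]

We compute the class of $\mathcal{N}$ in $K$-theory. Since Frobenius has zero differential, a tangent vector to $\Sht^\mu_y$ is a deformation of the chain that keeps $\cE_r$ fixed. Hence the tangent bundle has a filtration whose $i$-th graded piece is the tangent space of the Grassmannian of choices of $\cE_{i-1}$ given $\cE_i$. On $C$ we put
\[
\mathcal{S}_j=\cE_{2j-1}/\cE,\qquad\mathcal{Q}_j=\cE(\bar x)/\cE_{2j-1}\qquad(1\leq j\leq t).
\]
The piece with $i=2j$ is $\Hom(\mathcal{S}_j,\mathcal{Q}_j)$. For $i=2j-1$, we vary the subspace $\cE/\cE_{2j-1}(-\bar x)\simeq\mathcal{Q}_j$ of the fiber of $\cE_{2j-1}$ at $\bar x$. The quotient by this subspace is $\mathcal{S}_j$, so this piece is $\Hom(\mathcal{Q}_j,\mathcal{S}_j)$. The tangent bundle of $C$ is $\bigoplus_j\Hom(\mathcal{S}_j,\mathcal{Q}_j)$. Therefore
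\[
[N_{C/\Sht^\mu_y}]=\sum_j[\Hom(\mathcal{Q}_j,\mathcal{S}_j)].
\]

On $C_H$ we have $\mathcal{S}_j=\mathcal{S}'_j\oplus\mathcal{S}''_j$ and $\mathcal{Q}_j=\mathcal{Q}'_j\oplus\mathcal{Q}''_j$. The summands are the tautological line bundles and quotient bundles of the two projective spaces. The same computation applies to each of the two shtukas of rank $n$, and subtraction gives
\[
[\mathcal{N}]=\sum_j\bigl([\Hom(\mathcal{Q}'_j,\mathcal{S}''_j)]+[\Hom(\mathcal{Q}''_j,\mathcal{S}'_j)]\bigr).
\]
Let $\alpha$ and $\beta$ be the hyperplane classes on the $j$-th factor $\mathbb{P}^{n-1}\times\mathbb{P}^{n-1}$. Each of the two bundles with index $j$ has top Chern class $(-1)^{n-1}\sum_{i=0}^{n-1}\alpha^i\beta^{n-1-i}$. The square of this class is $n\,\alpha^{n-1}\beta^{n-1}$. Hence $e=n^t$.
\end{proof}

\subsection{The algebraicity for the exterior square}
\label{sec:ext}
For $\theta\in\Sim(\sigma)$, let $\omega_\theta$ span $\Hom_\Gamma(\wedge^2\sigma,\theta)$. The dual form $\omega_\theta^\vee$ spans $\Hom_\Gamma(\wedge^2\sigma^\vee,\theta^{-1})$. The level $\lev$ is again arbitrary.

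\begin{proposition}
\label{prop:key}
Let $\mu=(2,-2,\dots,2,-2)$ have length $2t$, and let $\theta\in\Sim(\sigma)$. The local subsystem of $\cK^\mu$ with stalk
\[
(\pi^{K_\lev})^\vee\otimes(\omega_\theta\otimes\omega_\theta^\vee)^{\otimes t}
\]
is algebraic.
\end{proposition}

\begin{proof}
It suffices to treat the generic stalk. There we may enlarge $\lev$, because push-forward from a higher level preserves cycles and induces the surjective restriction map on $(\pi^{K_\lev})^\vee$. For each $\eta\in\Sim(\pi)$ we choose $\chi$ as in Proposition \ref{prop:period}. We take $\lev$ so large that Section \ref{sec:cycle} applies to each of these finitely many $\chi$, and that each $\mathcal{P}_\chi$ is non-zero on $\pi^{K_\lev}$.

We first show that $z_\chi$ is an eigenvector of $\Gamma^r$. The geometric partial Frobenius morphisms commute with $f$ and with determinants, and each has degree $q^{2n-2}$ on the fibers of $Z$. So $z_\chi$ commutes with $F_i$ up to a non-zero constant that is independent of $i$ and $\chi$. The product of the two components of $\chi$ is $\eta^{-1}$. By geometric class field theory, the $i$-th copy of $\Gamma$ therefore acts on $\cL_\chi$ through $\eta^{\pm\nu_i}$, with one sign for all $i$ and $\eta$.

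It follows that $z_\chi$ transforms by one character $\theta(\eta)$ on all the odd legs and by one character $\theta'(\eta)$ on all the even legs. Moreover $\theta(\eta)$ is $\eta^{\pm1}$ times a character independent of $\eta$. In particular the map $\eta\mapsto\theta(\eta)$ is injective.

By Theorem \ref{thm:intersection}, $z_\chi$ is non-zero on some class of the form \eqref{eq:creation}. Such a class is invariant under the diagonal action of $\Gamma$ on the first two legs, so $\theta'(\eta)=\theta(\eta)^{-1}$. From \eqref{eq:stalk} we conclude that $\theta(\eta)\in\Sim(\sigma)$ and that
\[
z_\chi=\lambda\otimes(\omega_{\theta(\eta)}\otimes\omega^\vee_{\theta(\eta)})^{\otimes t},
\]
where $\lambda$ is a non-zero multiple of $\mathcal{P}_\chi$. The sets $\Sim(\pi)$ and $\Sim(\sigma)$ have the same finite cardinality, so every $\theta$ is of the form $\theta(\eta)$.

Fix $\theta$. Consider the space of those $\lambda\in(\pi^{K_\lev})^\vee$ for which $\lambda\otimes(\omega_\theta\otimes\omega_\theta^\vee)^{\otimes t}$ spans an algebraic subsystem. We have shown that this space is not zero. It is stable under the Hecke algebra of $K_\lev$, which acts on the generic fiber by correspondences. Since $\pi^{K_\lev}$ is a simple module over this algebra, the space is all of $(\pi^{K_\lev})^\vee$.
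\end{proof}

\begin{theorem}[Exterior square cases]
\label{thm:ext}
Let $\mu=(2,-2)$, and let $y$ be a geometric generic point of $X\times X$. Every class in $\cK^\mu_y$ that is fixed by the absolute Galois group of $\Fq(X\times X)$ is algebraic. These classes form a space of dimension $\dim\pi^{K_\lev}$ times the number of poles of $L(s,\pi,\wedge^2)$ on $\mathrm{Re}(s)=1$ modulo $2\pi i/\log q$.
\end{theorem}

\begin{proof}
Let $\Sim_0(\sigma)$ consist of the characters in $\Sim(\sigma)$ that factor through the degree. By Section \ref{sec:period}, its cardinality is the number of poles in question. The Galois group acts through the pairs of elements of $\pi_1(X_0,\bar x)$ of equal degree.

Since $\wedge^2\sigma$ is semisimple, the subspace of \eqref{eq:stalk} fixed by the pairs of degree zero is
\[
\bigoplus_{\theta,\theta'\in\Sim_0(\sigma)}(\pi^{K_\lev})^\vee\otimes\omega_\theta\otimes\omega_{\theta'}^\vee.
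\]
A pair of degree one acts on each summand by a scalar, and this scalar is $1$ exactly when $\theta=\theta'$. These summands are algebraic by Proposition \ref{prop:key}.
\end{proof}

\section{The Tate Conjecture}
\label{sec:tate}

\subsection{Generic fibers}
For a partition $\sP$ of $\{1,\dots,r\}$, let $X_0^\sP\subset X_0^r$ be the partial diagonal on which the legs in each part coincide. The partition into singletons gives $X_0^r$ itself. Let $G\subset\Gd$ be a subgroup normalized by $\sigma(\Gamma)$. The $G^\sP$-invariants in \eqref{eq:stalk} are stable under $\Gamma^\sP$. They define a local subsystem $\cK^\mu_{\sP,G}$ of the restriction of $\cK^\mu$ to $X_0^\sP$. The next theorem makes no assumption on the monodromy of $\pi$.

\begin{theorem}
\label{thm:invariants}
Let $G$ be $SL_m$, or the symplectic group of $\omega_\theta$ for some $\theta\in\Sim(\sigma)$. Then $\cK^\mu_{\sP,G}$ is algebraic for every type $\mu$ and every partition $\sP$.
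\end{theorem}

\begin{proof}
Replace each $\mu_i$ by $|\mu_i|$ entries $\pm1$ with coinciding legs. Then $V_\mu$ is a direct summand of the new representation, and the projection is surjective on invariants. By Lemma \ref{lem:alg}(ii), we may assume that all $\mu_i$ are $\pm1$.

We apply the first fundamental theorem of invariant theory to each part of $\sP$. It shows that the $G^\sP$-invariant linear forms on $V_\mu$ are spanned by products $b_\sQ=\bigotimes_{B\in\sQ}b_B$, where $\sQ$ refines $\sP$. Each factor $b_B$ is of one of the following kinds:
\begin{itemize}
\item the canonical pairing between $V$ and $V^\vee$;
\item in the symplectic case, $\omega_\theta$ on $V\otimes V$ or $\omega_\theta^\vee$ on $V^\vee\otimes V^\vee$;
\item in the case of $SL_m$, the determinant on $V^{\otimes m}$ or on $(V^\vee)^{\otimes m}$.
\end{itemize}
The line spanned by $b_\sQ$ is stable under $\Gamma^\sQ$. Thus $(\pi^{K_\lev})^\vee\otimes b_\sQ$ defines a local subsystem $\cL_\sQ$ over $X_0^\sQ$, and $\cK^\mu_{\sP,G}$ is the sum of the restrictions of the $\cL_\sQ$ to $X_0^\sP$. By Lemma \ref{lem:alg}(i), it is enough to treat $\cL_\sQ$ at the generic point of $X_0^\sQ$.

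At that point, legs in different parts of $\sQ$ are distinct. We may therefore reorder the modifications so that every part is an elementary block, with the blocks in any order we like. Let $\mu'$ be obtained by replacing every block by its sum. Then $b_\sQ$ factors through $V_{\mu'}$, and Lemma \ref{lem:alg}(ii) reduces us to the corresponding classes in $\cK^{\mu'}$.

If $G=SL_m$ or $\mu'$ is empty, the fibers of $\Sht^{\mu'}$ have dimension zero and every class is algebraic. Otherwise the entries of $\mu'$ are $\pm2$ and have sum zero, so we may take $\mu'=(2,-2,\dots,2,-2)$. The classes in question are then those of Proposition \ref{prop:key}.
\end{proof}

\begin{theorem}[Generic fiber cases]
\label{thm:generic}
Suppose that $G_\pi$ is $SL_m$ or a conjugate of $Sp_m$. Let $\mu$ be any type, $\sP$ any partition, and $y$ a geometric generic point of $X_0^\sP$. Then every Tate class in the $\pi$-component of the cohomology of $\Sht^\mu_y$ is algebraic.
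\end{theorem}

\begin{proof}
Let $G$ be the connected geometric monodromy group of $\sigma$. It is normalized by $\sigma(\Gamma)$. If $G$ is symplectic, then $\sigma$ preserves its form up to scalars, so the form is $\omega_\theta$ for some $\theta\in\Sim(\sigma)$. Thus $G$ is as in Theorem \ref{thm:invariants}.

The geometric fundamental group of $X_0^\sP$ surjects onto the product of the geometric fundamental groups of its factors. Hence the Zariski closure of the image of any open subgroup of the Galois group contains $G^\sP$. Every Tate class therefore lies in $\cK^\mu_{\sP,G}$.
\end{proof}

Representations with $G_\pi=Sp_m$ exist for every even $m$. In odd characteristic, for instance, \cite{LL} attaches one to the first cohomology, suitably twisted, of the hyperelliptic pencil $Y^2=F(T)(T-x)$. Here $F$ is any separable polynomial of degree $m$ \cite[Chapter 10]{KS}. The hypothesis on $G_\pi$ can also be deduced from a local condition.

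\begin{corollary}
\label{cor:st}
Suppose that some local component of $\pi$ is a twist of the Steinberg representation. The conclusion of Theorem \ref{thm:generic} holds in each of the following cases:
\begin{enumerate}[label=$(\mathrm{\roman*})$]
\item $m$ is even and $G_\pi$ is not the image of $SL_2$ under $\mathrm{Sym}^{m-1}$;
\item $\widetilde\pi$ is not a twist of $\pi$ by a character.
\end{enumerate}
\end{corollary}

\begin{proof}
The group $G_\pi$ is semisimple \cite{Deligne}. By local-global compatibility \cite{LL}, it contains a regular unipotent element of $GL_m$. By the classification in \cite[11.6]{Katz}, it is then one of the following: $SL_m$; $Sp_m$; $SO_m$ with $m$ odd; $G_2$ with $m=7$; or $\mathrm{Sym}^{m-1}(SL_2)$. This settles (i). Each of these groups other than $SL_m$ preserves a unique bilinear form up to scalars, and then $\widetilde\pi$ is a twist of $\pi$. This settles (ii).
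\end{proof}

\subsection{Special fibers}
Over a closed point the Galois group is smaller, so there are more Tate classes. We obtain them by combining our cycles with the partial Frobenius morphisms.

\begin{theorem}[Special fiber cases]
\label{thm:special}
Suppose that $G_\pi$ is $SL_m$ or a conjugate of $Sp_m$. Let $v$ be a closed point of $X_0$ such that some power of $\phi(\pi)(\Frob_v)$ generates a Zariski dense subgroup of a maximal torus of $G_\pi$. Let $\mu$ be any type, and put $y=(\bar v,\dots,\bar v)$ with $\bar v$ a geometric point over $v$. Then every Tate class in the $\pi$-component of the cohomology of $\Sht^\mu_y$ is algebraic.
\end{theorem}

\begin{proof}
We identify $\cK^\mu_y$ with \eqref{eq:stalk} by a path in the diagonal. Let $G$ be as in the proof of Theorem \ref{thm:generic}. Let $g=\sigma(\Frob_v)^e$, $e>0$, generate a dense subgroup of a maximal torus $A$ of $G$. Every Tate class is invariant under the diagonal action of $A$. We show that all $A$-invariant classes are algebraic. As before, we may assume that all $\mu_i$ are $\pm1$.

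The $A$-invariant forms on $V_\mu$ are spanned by tensor products of weight vectors of total weight zero. The factors of such a product can be grouped into pairs of opposite weight. For $Sp_m$, this holds because the weights are $\pm\varepsilon_1,\dots,\pm\varepsilon_n$ with the $\varepsilon_i$ independent. For $SL_m$, the condition $\sum\mu_i=0$ shows that the product has weight zero for the maximal torus of $GL_m$. Each pair can then be taken to join a copy of $V$ to a copy of $V^\vee$.

Let $\sQ$ be the resulting partition into pairs. The element $g$ has $m$ distinct eigenvalues, so the projector onto any weight line is a polynomial in $g$, and also a polynomial in $g^{-1}$. Up to a scalar, our product is obtained from $b_\sQ$ by applying such a projector to the first leg of each pair. By Theorem \ref{thm:LX}(ii), it is therefore enough to treat the translates of $(\cL_\sQ)_y$ by the operators
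\[
F=\prod_iF_i^{\,j_ie\deg v},\qquad j_i\geq0,
\]
where $i$ runs over the first legs of the pairs.

The subsystem $\cL_\sQ$ over $X_0^\sQ$ is algebraic by Theorem \ref{thm:invariants}. Start from the generic point of $X_0^\sQ$ and apply the factors of $F$ one at a time. Legs in different pairs are algebraically independent, and a generic point of $X_0$ differs from all its Frobenius iterates. So the hypotheses of Lemma \ref{lem:alg}(iii) hold at every step. Thus the translate of $\cL_\sQ$ by $F$ is algebraic at the generic point of $F(X_0^\sQ)$. This irreducible closed subset contains $F(y)=y$, and Lemma \ref{lem:alg}(i) completes the proof.
\end{proof}

The hypothesis on $v$ holds for infinitely many places, by Serre's theorem on Frobenius tori in the form given by Chin \cite[\S5]{Chin}.

\end{document}
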